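\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=32mm,bottom=40mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\QQ}{\mathbb{Q}}
\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\Aff}{\mathbb{A}}
\newcommand*{\Gm}{\mathbb{G}_{\mathrm m}}

\begin{document}

\title[Hodge numbers with prescribed outer part]{The construction problem for Hodge numbers with prescribed outer part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $n$-dimensional smooth complex projective varieties with exactly prescribed Hodge numbers.
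The outer Hodge numbers $h^{1,0},\ldots,h^{n,0}$ may be chosen freely as long as none of them lies strictly between $0$ and $h^{1,0}-1$,
and the remaining primitive Hodge numbers only have to satisfy linear lower bounds.
Conversely, we show that this condition on the outer Hodge numbers is necessary outside a set of density zero.
Hence the possible outer Hodge numbers have density exactly $1/n$, and they are unrestricted if $h^{1,0}\le2$.
We also realize almost all formal Betti numbers, including the middle one.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of a smooth complex projective variety $X$ of dimension $n$ splits into the spaces $H^{p,q}(X)\cong H^q(X,\Omega_X^p)$,
whose dimensions $h^{p,q}$ form the Hodge diamond of $X$. These numbers satisfy
\begin{equation}\label{eq:sym}
h^{0,0}=1\;,\qquad h^{p,q}=h^{q,p}=h^{n-p,n-q}\;.
\end{equation}
By the hard Lefschetz theorem, the \emph{primitive Hodge numbers} are non-negative:
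\begin{equation}\label{eq:lef}
l^{p,q}:=h^{p,q}-h^{p-1,q-1}\ge0\quad\text{for } p+q\le n\;.
\end{equation}
Here and below, Hodge numbers with an index outside $\{0,\ldots,n\}$ are zero.

A \emph{formal Hodge diamond} is a collection of integers $(h^{p,q})_{0\le p,q\le n}$ satisfying \eqref{eq:sym} and \eqref{eq:lef}.
To give one is the same as to give arbitrary non-negative integers $h^{1,0},\ldots,h^{n,0}$, the \emph{outer} Hodge numbers,
together with arbitrary non-negative integers $l^{p,q}$, the \emph{inner} primitive Hodge numbers, indexed by
\[ I=\{(p,q)\mid p\ge q\ge1,\ p+q\le n\}\;. \]
The following problem is discussed in Simpson's survey \cite{simpson}.

\begin{question}\label{question}
Which formal Hodge diamonds are realized by smooth complex projective varieties?
\end{question}

Schreieder \cite[Theorem~3]{schreieder} realized all Hodge numbers outside the middle row $p+q=n$ under two assumptions.
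The numbers $l^{p,p}$ have to exceed a constant, and either $h^{1,0}=\cdots=h^{n-3,0}=0$ or at most one of $h^{1,0},\ldots,h^{n-1,0}$ is non-zero.
He also showed that not every formal Hodge diamond occurs. For instance, all surfaces satisfy $h^{1,1}>h^{2,0}$.

Paulsen and Schreieder \cite[Theorem~2]{paulsen-schreieder} treated the whole diamond, at the price of replacing equalities by congruences:
every formal Hodge diamond is realized modulo any given integer $m\ge2$.
Van Dobben de Bruyn and Paulsen \cite{dobben-paulsen} proved an analogue in positive characteristic.

In this paper we realize the whole diamond exactly, under a condition on the outer Hodge numbers which turns out to be asymptotically necessary.

\begin{theorem}\label{theorem:main}
For every $n\ge2$ there is a constant $C$ with the following property.
Let $(h^{p,q})$ be an $n$-dimensional formal Hodge diamond such that
\begin{enumerate}
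\item[(i)] for each $2\le p\le n$, either $h^{p,0}=0$ or $h^{p,0}\ge h^{1,0}-1$;
\item[(ii)] $l^{p,q}\ge C\,(h^{2,0}+\cdots+h^{n,0})$ for all $(p,q)\in I$ with $p>q$;
\item[(iii)] $l^{p,p}\ge C\,\bigl(1+\sum_{r\ge s+2}l^{r,s}\bigr)$ for all $1\le p\le n/2$, where the sum runs over $s\ge0$ and $r+s\le n$.
\end{enumerate}
Then there is an $n$-dimensional smooth complex projective variety $X$ with $h^{p,q}(X)=h^{p,q}$ for all $0\le p,q\le n$.
\end{theorem}

Conditions (i), (ii) and (iii) can be met one after the other within any given residue classes modulo $m$.
So Theorem~\ref{theorem:main} contains the theorem of Paulsen and Schreieder.
Moreover, (ii) and (iii) put no restriction on the outer Hodge numbers, and (i) is empty if $h^{1,0}\le2$.
In particular, \emph{every} sequence $h^{2,0},\ldots,h^{n,0}$ of non-negative integers occurs on a variety with $b_1=0$.

Our second theorem says that a failure of (i) forces some outer Hodge number to be large.

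\begin{theorem}\label{theorem:converse}
Let $X$ be an $n$-dimensional smooth complex projective variety and let $2\le p\le n$.
If $a=h^{p,0}(X)$ satisfies $0<a<h^{1,0}(X)-1$, then
\[ h^{2,0}(X)\ge(a+1)\bigl(h^{1,0}(X)-a-1\bigr)\qquad\text{or}\qquad h^{p+1,0}(X)\ge a\bigl(h^{1,0}(X)-a\bigr)\;. \]
\end{theorem}

For example, the outer Hodge numbers $(g,g-2,0,\ldots,0)$ do not occur for any $g\ge3$, so the threshold in (i) cannot be lowered.
Together, the two theorems give an asymptotic solution of Question~\ref{question} for the outer Hodge numbers in every dimension.

\begin{corollary}\label{corollary:density}
Fix $n\ge2$. With $O(N^{n-1}\log N)$ exceptions, a vector $(h^{1,0},\ldots,h^{n,0})\in\{0,\ldots,N\}^n$ consists of the outer Hodge numbers of an
$n$-dimensional smooth complex projective variety if and only if
\[ h^{p,0}\ge h^{1,0}\quad\text{for all } 2\le p\le n\;. \]
In particular, the vectors which occur have density $1/n$.
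\end{corollary}

The sum in (iii) involves neither $h^{1,0}$ nor the numbers $l^{p+1,p}$.
This yields an asymptotic solution for the Betti numbers as well, extending \cite[Corollary~4]{schreieder} (with a different constant) to the middle degree.

\begin{corollary}\label{corollary:betti}
Let $n\ge2$ and let $C$ be as in Theorem~\ref{theorem:main}.
Let $b_0=1,b_1,\ldots,b_{2n}$ be non-negative integers such that $b_k=b_{2n-k}$, such that $b_k$ is even for odd $k$, and such that $b_k\ge b_{k-2}$ for $2\le k\le n$.
If $b_{2p}-b_{2p-2}\ge C$ for all $1\le p\le n/2$, then these are the Betti numbers of an $n$-dimensional smooth complex projective variety.
\end{corollary}

Question~\ref{question} remains open in general. We do not determine the exceptions in Corollary~\ref{corollary:density}, and (ii) and (iii) are only sufficient conditions.
Their right hand sides cannot be replaced by sublinear functions, see Proposition~\ref{proposition:linear}.
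We do not know whether (ii) can be omitted when $h^{1,0}=0$, if one allows the $l^{p,p}$ to be large.
It can be omitted in this sense if at most one outer Hodge number is non-zero, see Corollary~\ref{corollary:single}.

As in \cite{paulsen-schreieder}, the proof of Theorem~\ref{theorem:main} first fixes the outer Hodge numbers and then corrects the inner ones by blow-ups.
Section~\ref{section:outer} realizes the outer Hodge numbers by an explicit abelian cover with small Betti numbers.
Section~\ref{section:inner} shows that, in any birational class, the numbers $l^{p,q}$ with $p>q\ge1$ can be raised by arbitrary prescribed amounts.
This is an exact version of \cite[Theorem~5]{paulsen-schreieder}.
Section~\ref{section:inequalities}, on which the constructions do not depend, contains the proofs of Theorem~\ref{theorem:converse} and Corollary~\ref{corollary:density}.

\section{Outer Hodge numbers}\label{section:outer}

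\begin{proposition}\label{proposition:outer}
For every $n\ge2$ there is a constant $c_0$ with the following property.
If the non-negative integers $h^{1,0},\ldots,h^{n,0}$ satisfy condition {\rm(i)} of Theorem~\ref{theorem:main},
then they are the outer Hodge numbers of an $n$-dimensional smooth complex projective variety $X$ with
\[ \sum_k b_k(X)\le c_0\,(1+h^{1,0}+\cdots+h^{n,0})\;. \]
\end{proposition}

\begin{proof}
Let $B$ be a curve of genus $g=h^{1,0}$ and let $J$ be the set of all $2\le j\le n$ with $h^{j,0}>0$.
For $j\in J$, the integer $r_j=h^{j,0}-g+1$ is non-negative by (i).
Choose a non-square $f_j\in\CC(B)$ which has odd order at exactly $2r_j$ points.
This is possible for $r_j>0$ because every divisor class of even degree is divisible by $2$.
If $r_j=0$, then $g\ge2$ and we use a non-trivial $2$-torsion class.
By the Riemann--Hurwitz formula, the double cover of $B$ defined by $\sqrt{f_j}$ has genus $g+h^{j,0}$.

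Consider the polynomials
\[ a(x)=x(x-1)(x+1)\;,\qquad b(x)=x(x-1)(x-2)\;. \]
The curves $y^2=a(x)$ and $y^2=b(x)$ are elliptic, while $y^2=a(x)b(x)$ is rational.
On $B\times(\PP^1)^{n-1}$, with coordinates $x_2,\ldots,x_n$ on the last factors, put
\[ F_j=f_j\cdot a(x_2)\cdots a(x_{j-1})\cdot b(x_j)\qquad(j\in J)\;. \]
These functions are independent modulo squares, as one sees by looking at the largest index in a product.
Let $X_0$ be the normalization of $B\times(\PP^1)^{n-1}$ in the field obtained by adjoining all $\sqrt{F_j}$.
We use a projective resolution of singularities $\mathcal R$ which commutes with smooth morphisms \cite[Theorem~3.36]{kollar-resolution}, and we put $X=\mathcal R(X_0)$.

We first compute the holomorphic forms on $X$.
Let $\widetilde B$ be the smooth projective curve with function field $\CC(B)(\sqrt{f_j}\mid j\in J)$, and let $G_1$ be its Galois group over $B$.
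Let $D$ be the smooth projective curve with function field $\CC(x)(\sqrt a,\sqrt b)$, and let $G_2$ be its Galois group over $\PP^1$.
The square roots $\sqrt{f_j}$, $\sqrt a$, $\sqrt b$ define characters $\psi_j$ of $G_1$ and $\alpha,\beta$ of $G_2$.
The group $G_1\times G_2^{n-1}$ acts on $Y=\widetilde B\times D^{n-1}$, and it acts on $\sqrt{F_j}$ through the character
\[ w_j=(\psi_j,\alpha,\ldots,\alpha,\beta,1,\ldots,1)\;, \]
with $\beta$ in position $j$. Thus $X_0=Y/H$, where $H=\bigcap_j\ker w_j$.
The holomorphic forms on a resolution of $Y/H$ are the $H$-invariant holomorphic forms on $Y$ \cite{freitag}.
Hence $\bigoplus_pH^0(X,\Omega^p_X)$ is the direct sum of the eigenspaces in $\bigoplus_pH^0(Y,\Omega_Y^p)$ of the distinct characters
$w_K=\prod_{j\in K}w_j$, where $K\subset J$.

By the K\"unneth formula, each of these eigenspaces is a tensor product of eigenspaces on the factors of $Y$.
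On $D$, the trivial character contributes only the constants, $\alpha$ and $\beta$ contribute one $1$-form each, and $\alpha\beta$ contributes nothing.
There are three cases.
\begin{itemize}
\item For $K=\emptyset$, we obtain the constants and the $g$-dimensional space of $1$-forms on $B$.
\item For $K=\{j\}$, we obtain a space of $j$-forms of dimension $h^{j,0}$.
\item If $|K|\ge2$, let $i\ge2$ be the second largest element of $K$. The $i$-th component of $w_K$ is $\alpha\beta$, so the eigenspace is zero.
\end{itemize}
Therefore $X$ has the desired outer Hodge numbers.

To bound the Betti numbers, we study the projection $f\colon X\to B$.
For $\varepsilon\in\{0,1\}^J$, let $M_\varepsilon$ be the normalization of $\Aff^1_t\times(\PP^1)^{n-1}$ in the field obtained by adjoining square roots of the functions
$t^{\varepsilon_j}a(x_2)\cdots a(x_{j-1})b(x_j)$, $j\in J$.
Let $z\in B$, let $t$ be a local parameter at $z$, and let $\varepsilon_j$ be the parity of the order of $f_j$ at $z$.
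On a suitable \'etale neighbourhood $U$ of $z$, the map $t\colon U\to\Aff^1$ is \'etale and each $f_j$ is $t^{\varepsilon_j}$ times a square.
Since normalization and $\mathcal R$ commute with \'etale base change, we get
\[ X\times_BU\cong\mathcal R(M_\varepsilon)\times_{\Aff^1}U\;. \]
For given $n$, there are only finitely many pairs $(J,\varepsilon)$. So the Betti numbers of all fibres of $f$ are bounded in terms of $n$.
Moreover, $M_0$ is a product with $\Aff^1$, and hence so is $\mathcal R(M_0)$.
It follows that $f$ is smooth outside the set $\Sigma\subset B$ of points where some $f_j$ has odd order. We have $|\Sigma|\le4\sum_{j\in J}h^{j,0}$.

Choose a triangulation of $B$ with $O(1+g+|\Sigma|)$ simplices which has $\Sigma$ among its vertices.
The sheaves $R^kf_*\QQ$ are constant on the open simplices and have stalks of bounded dimension.
Hence their cohomology groups have dimension $O(1+g+|\Sigma|)$, with a constant depending only on $n$.
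The Leray spectral sequence gives the claimed bound.
\end{proof}

\section{Inner Hodge numbers}\label{section:inner}

The goal of this section is the following result.

\begin{theorem}\label{theorem:inner}
For every $n\ge2$ there is a constant $c$ with the following property.
Let $X$ be an $n$-dimensional smooth complex projective variety and let $(v^{p,q})_{(p,q)\in I}$ be non-negative integers with
\[ v^{p,p}\ge c\,\Bigl(1+\sum_{(r,s)\in I,\ r\ge s+2}v^{r,s}\Bigr)\quad\text{for all } 1\le p\le n/2\;. \]
Then there is a sequence of blow-ups $X'\to X$ along smooth centres such that $l^{p,q}(X')=l^{p,q}(X)+v^{p,q}$ for all $(p,q)\in I$.
\end{theorem}

If $\widetilde X$ is the blow-up of $X$ along a smooth subvariety $Z$ of codimension $e$, then the blow-up formula \cite[Theorem~7.31]{voisin} gives
\begin{equation}\label{eq:blowup}
l^{p,q}(\widetilde X)=l^{p,q}(X)+h^{p-1,q-1}(Z)-h^{p-e,q-e}(Z)\quad\text{for } p+q\le n\;.
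\end{equation}
We cannot cancel unwanted contributions by repeating a blow-up, as one does modulo $m$. So we need centres with very few non-zero Hodge numbers.

We compute these with the Hodge--Deligne polynomial $E(Y)\in\ZZ[u,v]$, defined by the mixed Hodge structure on $H_c^*(Y)$.
It is additive for stratifications and multiplicative for products, and it equals $\sum(-1)^{p+q}h^{p,q}(Y)u^pv^q$ if $Y$ is smooth and projective.
We call $Y$ \emph{diagonal} if $E(Y)\in\ZZ[uv]$. Toric varieties, quadrics and open subsets of $\PP^1$ are diagonal.
A \emph{good pair} $Z\subset W$ consists of a variety $W$ obtained from a projective space by successive blow-ups along smooth diagonal centres,
and a smooth irreducible hypersurface $Z$ in $W$.

The next lemma is a standard case of the principalization of monomial ideals, cf.\ \cite{goward}.

\begin{lemma}\label{lemma:elimination}
Let $\Delta$ be a simple normal crossing divisor on a smooth projective variety, and let $\psi$ be a rational function which is invertible outside $\Delta$.
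Then $\psi$ becomes a morphism to $\PP^1$ after finitely many blow-ups, each along a component of the intersection of two components of the total transform of $\Delta$.
\end{lemma}

\begin{proof}
Consider the components of the intersections of a zero divisor of $\psi$ with a polar divisor of $\psi$.
Assign to each of them the weight $(\alpha,\beta)$, where $\alpha\ge\beta>0$ are the two multiplicities, and blow up one of lexicographically maximal weight.
By symmetry, assume that the zero has order $\alpha$. Then $\psi$ has order $\alpha-\beta$ along the exceptional divisor.
If $\alpha=\beta$, no new intersection of the above kind appears.
Otherwise, every polar divisor meeting the centre has multiplicity at most $\beta$ by maximality, so all new weights have first entry less than $\alpha$.
In both cases the number of components of weight $(\alpha,\beta)$ drops.
After finitely many steps, zeros and poles are disjoint.
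\end{proof}

Our first centres are models of quotients of products of curves.
Such quotients were used by Cynk and Hulek \cite{cynk-hulek} and by Schreieder \cite[Section~3]{schreieder}.
We need models which lie in a good pair.

\begin{lemma}\label{lemma:cyclic}
Let $a>b\ge0$ and $g\ge1$. There is a good pair $Z\subset W$ with $\dim Z=a+b$ such that $h^{a,b}(Z)=h^{b,a}(Z)=g$ and all other $h^{p,q}(Z)$ with $p\ne q$ vanish.
\end{lemma}

\begin{proof}
Put $d=a+b$, $m=2g+1$ and $U=\PP^1\setminus\{0,1,\infty\}$. Let $\varepsilon_i=1$ for $1\le i\le a$ and $\varepsilon_i=-1$ for $a<i\le d$.
In affine coordinates $x_1,\ldots,x_d,y$ on $\PP^{d+1}$, consider
\[ \psi=y^{-m}\prod_{i=1}^d\bigl(x_i(x_i-1)\bigr)^{\varepsilon_i}\;. \]
We first apply Lemma~\ref{lemma:elimination} to the coordinate hyperplanes and to each of the functions $x_1,\ldots,x_d,y$.
This gives a smooth toric variety $W_0$ with a birational toric morphism to $(\PP^1)^d\times\PP^1$.
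Let $\Delta\subset W_0$ be the union of the toric boundary and the divisors $\{x_i=1\}$.

We stratify $(\PP^1)^d$ by the sets $S=U^K\times\{z\}$, where $K\subset\{1,\ldots,d\}$ and $z\in\{0,1,\infty\}^{K^c}$.
For $i\notin K$, let $t_i$ be $x_i$, $x_i-1$ or $1/x_i$ according as $z_i$ is $0$, $1$ or $\infty$.
The $t_i$ identify the neighbourhood $A_S=U^K\times\prod_{i\notin K}(U\cup\{z_i\})$ of $S$ with an open subset of $U^K\times\Aff^{K^c}$.
The pair $(W_0,\Delta)$ has the following property for each $S$.
\begin{itemize}
\item[$(*)$] Over $A_S$, the pair is the restriction of $U^K\times(T,\partial T)$. Here $T$ is a smooth toric variety with boundary $\partial T$
and torus coordinates $(t_i)_{i\notin K}$ and $y$, which is proper over $\Aff^{K^c}\times\PP^1$.
\end{itemize}
Indeed, over the open set where some of the $x_i$ lie in $\Gm$, the variety $W_0$ is the product of these copies of $\Gm$ with a toric variety in the other coordinates.
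If $z_i=1$, we regard $(\Gm,\{1\})$ as an open part of the toric pair $(\Aff^1,\{0\})$ with coordinate $t_i$.

In particular, $\Delta$ has simple normal crossings. We now apply Lemma~\ref{lemma:elimination} to $\Delta$ and $\psi$ and obtain a morphism $\psi\colon W\to\PP^1$.
Each of these blow-ups preserves $(*)$. Each centre is a disjoint union of pieces $U^K\times O$, where $O$ is a torus orbit over the origin of $\Aff^{K^c}$, so it is diagonal.
Let $Z=\psi^{-1}(\lambda)$ be a general fibre. It is smooth and has no component in the boundary.
Its open part is the irreducible variety
\[ Z^0=\Bigl\{(x,y)\in U^d\times\Gm\Bigm|\lambda y^m=\prod_i\bigl(x_i(x_i-1)\bigr)^{\varepsilon_i}\Bigr\}\;. \]
Thus $Z\subset W$ is a good pair.

We claim that $Z\setminus Z^0$ is diagonal. Over the open stratum $U^d$, the variety $Z$ coincides with $Z^0$. So let $S$ be a stratum with $K^c\ne\emptyset$.
Over $A_S$, the function $\psi$ is a unit on $A_S$ times a monomial
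\[ \chi=y^{-m}\prod_{i\notin K}t_i^{e_i}\;,\qquad e_i\in\{\pm1,\pm2\}\;. \]
Let $O\subset T$ be an orbit over the origin. Since $\chi$ is a morphism to $\PP^1$ near $O$, its restriction to $O$ is $0$, $\infty$, or a character of the torus $O$.
In the first two cases $Z$ misses $U^K\times O$. In the last case, the character is primitive because $m$ is odd and $K^c\ne\emptyset$.
It is then part of a coordinate system on $O$, so $Z\cap(U^K\times O)\cong U^K\times\Gm^{\dim O-1}$. This proves the claim.

It remains to compute $E(Z^0)$. The smooth projective curve $\Gamma$ given by $w^m=x(x-1)$ has genus $g$.
It is a $\mu_m$-cover of $\PP^1$, totally ramified over $0,1,\infty$. Let $\Gamma^0$ be the preimage of $U$.
For each non-trivial character $\rho$ of $\mu_m$, the $\rho$-eigenspace of $H_c^*(\Gamma^0,\CC)$ is $H^1(\Gamma,\CC)_\rho$, which is one-dimensional since $U$ has Euler number $-1$.
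It has type $(1,0)$ for $g$ of the characters and type $(0,1)$ for their conjugates.
Now $Z^0$ is the quotient of $(\Gamma^0)^d$ by the kernel of the map $\mu_m^d\to\mu_m$, $\zeta\mapsto\prod\zeta_i^{\varepsilon_i}$. Hence
\[ H_c^*(Z^0,\CC)=H_c^*(U^d,\CC)\oplus\bigoplus_{\rho\ne1}H^1(\Gamma,\CC)_\rho^{\otimes a}\otimes H^1(\Gamma,\CC)_{\bar\rho}^{\otimes b}\;. \]
We conclude that $E(Z)-(-1)^dg\,(u^av^b+u^bv^a)\in\ZZ[uv]$.
\end{proof}

For the Hodge numbers on or next to the central column, we use quadric bundles. The point is that the ambient space $W$ stays fixed.

\begin{lemma}\label{lemma:quadric}
Let $d\ge1$ and let $W$ be the blow-up of $\PP^{d+1}$ along a linear $\PP^{d-1}$.
There are good pairs $Z_k\subset W$, $k\ge1$, whose Hodge numbers $h^{p,q}(Z_k)$ with $p+q\ne d$ are independent of $k$, and such that the following holds.
\begin{enumerate}
\item[(a)] If $d$ is even, then $Z_k$ is diagonal and $h^{d/2,d/2}(Z_k)-(d+1)k$ is independent of $k$.
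\item[(b)] If $d=2e+1$ is odd, then $h^{e+1,e}(Z_k)=h^{e,e+1}(Z_k)=(e+1)k$, and all other $h^{p,q}(Z_k)$ with $p\ne q$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
The variety $W\subset\PP^{d+1}\times\PP^1$ is a $\PP^d$-bundle over $\PP^1$.
Let $(s:t)$ be coordinates on the base and $(x_0:\cdots:x_d)$ coordinates on the fibres, such that the map to $\PP^{d+1}$ is $(sx_0:tx_0:x_1:\cdots:x_d)$.
Choose binary forms $a_0,a_1,\ldots,a_d$ of degrees $k+2,k,\ldots,k$ whose product has $\delta=(d+1)k+2$ distinct roots.
Then
\[ Z_k=\Bigl\{\sum_{i=0}^da_i(s,t)\,x_i^2=0\Bigr\} \]
is a smooth ample divisor of bidegree $(2,k)$.
By the Lefschetz hyperplane theorem, it is connected and its Hodge numbers outside the middle row are determined by $W$.
The map $Z_k\to\PP^1$ has $\delta$ singular fibres, all of corank one.
So the Euler number of $Z_k$ is $(-1)^d\delta$ plus twice that of a smooth quadric of dimension $d-1$.
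Hence $b_d(Z_k)-(d+1)k$ is independent of $k$.

By Tsen's theorem, the quadratic form is, over a dense open subset $V\subset\PP^1$, a sum of hyperbolic planes and a form of rank $1$ or $2$.
If $Q\to V$ is the family of quadrics defined by a form of rank $r$, and $Q'\to V$ is obtained by adding a hyperbolic plane $xy$, then
\[ E(Q')=uv\cdot E(Q)+\bigl(1+(uv)^r\bigr)E(V)\;, \]
as one sees by distinguishing $x=0$ and $x\ne0$. The finitely many fibres outside $V$ are diagonal.
If $d$ is even, the remaining form has rank $1$ and defines the empty set, so $Z_k$ is diagonal.
If $d=2e+1$, it has rank $2$ and defines an open part of the double cover $\Gamma\to\PP^1$ branched at the $\delta$ roots of the discriminant.
Then $E(Z_k)-(uv)^eE(\Gamma)\in\ZZ[uv]$, and $\Gamma$ has genus $(e+1)k$.
\end{proof}

Fix $n\ge2$. We call $v\in\ZZ^I$ \emph{admissible} if every $n$-dimensional smooth complex projective variety $X$ admits a sequence of blow-ups $X'\to X$ along smooth centres with
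$l^{p,q}(X')=l^{p,q}(X)+v^{p,q}$ for all $(p,q)\in I$. Sums of admissible vectors are admissible.
Let $e_{p,q}$ be the standard basis of $\ZZ^I$ and let $\Lambda\subset\ZZ^I$ be the sublattice spanned by the $e_{p,p}$.
Following \cite[Lemma~6]{paulsen-schreieder}, we place our centres above a point of $X$.

\begin{lemma}\label{lemma:admissible}
Put $k_0=n!$.
\begin{enumerate}
\item[(a)] For each $(r,s)\in I$ with $r>s$, there is $w_{r,s}\in\Lambda$ such that $w_{r,s}+e_{r,s}$ is admissible.
\item[(b)] For each $(r,s)\in I$ with $r\le s+1$, there is $w'_{r,s}\in\Lambda$ such that $w'_{r,s}+kk_0e_{r,s}$ is admissible for all $k\ge1$.
\item[(c)] There is $w\in\Lambda$ such that $w+\sigma$ is admissible for all $\sigma\in\Lambda$ with entries in $\{0,\ldots,k_0-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subset W$ be a good pair with $d=\dim Z\le n-2$, such that $h^{p,q}(Z)=0$ whenever $p\ne q$ and $p+q\ne d$.
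Blow up a point of $X$ and choose a linear $\PP^{d+1}$ in the exceptional divisor.
Then blow up the ambient variety successively along the centres which turn $\PP^{d+1}$ into $W$. The strict transform of $\PP^{d+1}$ is $W$.
By \eqref{eq:blowup}, the effect so far is a vector in $\Lambda$ which does not depend on $X$ or $Z$.

Finally, blow up $Z$, which has codimension $e=n-d\ge2$.
For $p+q\le n$ we have $p+q-2e<d$, so the last term in \eqref{eq:blowup} does not involve the middle row of $Z$.
The total effect is therefore
\[ w_Z+\sum_{(r,s)\in I,\ r+s=d+2}h^{r-1,s-1}(Z)\,e_{r,s}\;, \]
where $w_Z\in\Lambda$ depends only on the blow-ups defining $W$ and on the Hodge numbers of $Z$ outside the middle row.

Part (a) now follows from Lemma~\ref{lemma:cyclic} with $(a,b,g)=(r-1,s-1,1)$.
For $(r,s)\ne(1,1)$, part (b) follows from Lemma~\ref{lemma:quadric} with $d=r+s-2$, since $d+1$ divides $k_0$.
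For $(r,s)=(1,1)$ it holds because blowing up a point has the effect $e_{1,1}$.

For (c), let $1\le p\le n/2$. Blow up a point, and then a linear $\PP^{p-1}$ in the exceptional divisor.
By \eqref{eq:blowup}, the effect is $e_{1,1}+(e_{1,1}+\cdots+e_{p,p})$. These vectors and $e_{1,1}$ generate $\Lambda$ as a group.
So each of the finitely many $\sigma$ in (c) is a difference $\sigma^+-\sigma^-$ of admissible vectors in $\Lambda$, and we take $w=\sum_\sigma\sigma^-$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:inner}]
We have to show that $v$ is admissible. The vectors in Lemma~\ref{lemma:admissible} depend only on $n$.
For each $(r,s)\in I$ with $r\ge s+2$, we use part (a) of the lemma $v^{r,s}$ times.
For each $(r,s)\in I$ with $r=s+1$, we divide $v^{r,s}$ by $k_0$ with remainder, and use part (b) at most once and part (a) fewer than $k_0$ times.
This gives an admissible vector $v'$ with $v-v'\in\Lambda$, whose entries at the positions $(p,p)$ have absolute value at most
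$c_1(1+\sum_{r\ge s+2}v^{r,s})$ for a constant $c_1$ depending only on $n$.

If $c$ is large enough, all entries at the positions $(p,p)$ of the vector $v-v'-w-\sum_pw'_{p,p}\in\Lambda$ are at least $k_0$.
Division with remainder writes this vector as $\sigma+\sum_pk_pk_0e_{p,p}$, with $k_p\ge1$ and $\sigma$ as in part (c). Then
\[ v=v'+(w+\sigma)+\sum_{1\le p\le n/2}\bigl(w'_{p,p}+k_pk_0e_{p,p}\bigr) \]
is a sum of admissible vectors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Put $C=c+4c_0+1$, $N=h^{2,0}+\cdots+h^{n,0}$ and $N'=\sum_{r\ge s+2}l^{r,s}\ge N$.
If $N>0$, then $h^{1,0}\le N+1$ by (i), and Proposition~\ref{proposition:outer} gives a variety $X$ with the desired outer Hodge numbers and with total Betti number at most $4c_0N$.
If $N=0$, let $X$ be the product of $\PP^{n-1}$ and a curve of genus $h^{1,0}$. Its only non-zero inner primitive Hodge number is $l^{1,1}=1$.

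In both cases, put $v^{p,q}=l^{p,q}-l^{p,q}(X)$ for $(p,q)\in I$. By (ii), we have $0\le v^{p,q}\le l^{p,q}$ for $p>q$. By (iii), we have
\[ v^{p,p}\ge C(1+N')-4c_0N-1\ge c(1+N')\;. \]
So Theorem~\ref{theorem:inner} applies. Since blow-ups do not change the outer Hodge numbers, the resulting variety has the given Hodge diamond.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:betti}]
Apply Theorem~\ref{theorem:main} with $l^{p,p}=b_{2p}-b_{2p-2}$ and $l^{p+1,p}=(b_{2p+1}-b_{2p-1})/2$, where $b_{-1}=0$, and with $l^{r,s}=0$ for $r\ge s+2$.
\end{proof}

\begin{corollary}\label{corollary:single}
Let $n\ge2$. Prescribe non-negative integers $l^{p,q}$ for all $p>q\ge0$ with $p+q\le n$, such that at most one of $l^{1,0},\ldots,l^{n,0}$ is non-zero.
Then, for all sufficiently large values of the $l^{p,p}$ with $1\le p\le n/2$, the resulting formal Hodge diamond is realized by a smooth complex projective variety.
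\end{corollary}

\begin{proof}
If all $l^{k,0}$ with $k\ge1$ vanish, let $X=\PP^n$. If $l^{k,0}=g>0$, let $X=Z\times\PP^{n-k}$, where $Z$ is given by Lemma~\ref{lemma:cyclic} for $(a,b)=(k,0)$.
Then $X$ has the desired outer Hodge numbers, and $l^{p,q}(X)=0$ for $p>q\ge1$. Now apply Theorem~\ref{theorem:inner}.
\end{proof}

\section{Inequalities}\label{section:inequalities}

In this section, $X$ is a smooth complex projective variety of dimension $n\ge2$, and $q=h^{1,0}(X)$ denotes its irregularity.
A \emph{pencil} of genus $g$ is a surjective morphism with connected fibres from $X$ onto a smooth curve of genus $g$.
A subspace of $H^0(X,\Omega_X^1)$ is \emph{isotropic} if the wedge product of any two of its elements vanishes.
By the Castelnuovo--de Franchis theorem, an isotropic subspace of dimension at least $2$ is pulled back from the base of a pencil, see \cite[Section~1]{catanese}.

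We need a numerical criterion for the existence of a pencil of large genus.
The bounds of Castelnuovo--de Franchis type in \cite{lazarsfeld-popa,gonzalez} are linear in $q$ and do not suffice for this, so we prove the following auxiliary statement.
The first step of the proof is the minimization argument of Kempf and Ness \cite{kempf-ness}.

\begin{lemma}\label{lemma:pencil}
If $q\ge3$ and $4h^{2,0}(X)<q^2$, then $X$ has a pencil of genus at least $q/2$.
\end{lemma}

\begin{proof}
Suppose not. Then the maximal dimension $\gamma$ of an isotropic subspace of $V=H^0(X,\Omega_X^1)$ is less than $q/2$.
Let $S\subset X$ be a smooth surface cut out by hyperplane sections.
By the Lefschetz hyperplane theorem, $1$-forms and $2$-forms on $X$ restrict injectively to $S$.
We work on $S$ and write $\|\sigma\|^2=\int_S\sigma\wedge\bar\sigma$ for a holomorphic $2$-form $\sigma$.
For $\alpha\in V$, let $\theta_\alpha\in H^{1,1}(S,\RR)$ be the class of $i\alpha\wedge\bar\alpha$. Then $\theta_\alpha\cdot\theta_\beta=\|\alpha\wedge\beta\|^2$.

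Fix a Hermitian metric on $V$. For a basis $\alpha_1,\ldots,\alpha_q$ of volume one, put $\theta=\sum_j\theta_{\alpha_j}$.
This class does not change under unitary transformations of the basis. We claim that $\theta^2$ attains a positive minimum.
By the singular value decomposition, we may assume $\alpha_j=s_j\beta_j$, where the $\beta_j$ are orthonormal, $s_1\ge\cdots\ge s_q>0$ and $\prod s_j=1$.
The forms $\beta_1\wedge\beta_j$ with $j\le\gamma+1$ do not all vanish, since otherwise $\beta_1,\ldots,\beta_{\gamma+1}$ would span an isotropic subspace.
By compactness of the set of orthonormal bases, there is a fixed $\varepsilon>0$ with $\theta^2\ge\varepsilon s_1^2s_{\gamma+1}^2$.
Since $1\le s_1^\gamma s_{\gamma+1}^{q-\gamma}$, we get
\[ \theta^2\ge\varepsilon\,s_1^{2(q-2\gamma)/(q-\gamma)}\;. \]
The exponent is positive, so the sublevel sets of $\theta^2$ are compact. This proves the claim.

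From now on, we use the metric for which a minimizing basis is orthonormal.
We may assume that this basis diagonalizes the Hermitian form $\alpha\mapsto\theta_\alpha\cdot\theta$.
Replace $\alpha_j$ by $e^{tx_j}\alpha_j$, where the real numbers $x_j$ have sum zero, and differentiate $\theta^2$ at $t=0$.
This gives $\sum_jx_j\,\theta_{\alpha_j}\cdot\theta=0$. Hence there is $\lambda>0$ such that $\theta_\alpha\cdot\theta=\lambda$ for all unit vectors $\alpha$, and $\theta^2=q\lambda$.
For unit vectors $\alpha$ and $\beta$, the Hodge index theorem yields
\begin{equation}\label{eq:index}
\|\alpha\wedge\beta\|^2=\frac12(\theta_\alpha+\theta_\beta)^2\le\frac{\bigl((\theta_\alpha+\theta_\beta)\cdot\theta\bigr)^2}{2\,\theta^2}=\frac{2\lambda}q\;.
\end{equation}

Let $\sigma_1,\ldots,\sigma_h$, with $h=h^{2,0}(X)$, be an orthonormal basis of the image of $H^0(X,\Omega^2_X)$ in $H^0(S,\Omega^2_S)$.
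The form $\Theta=\sum_ji\alpha_j\wedge\bar\alpha_j$ on $S$ is independent of the orthonormal basis of $V$.
Given $x\in S$, choose this basis such that $\alpha_3,\ldots,\alpha_q$ vanish in $\Omega^1_{S}$ at $x$, and put $\sigma=\alpha_1\wedge\alpha_2$.
By the Cauchy--Schwarz inequality and \eqref{eq:index}, we have at $x$
\[ \frac12\,\Theta\wedge\Theta=\sigma\wedge\bar\sigma\le\frac{2\lambda}q\sum_{k=1}^h\sigma_k\wedge\bar\sigma_k\;. \]
The outer terms do not depend on the choice of basis. Integrating over $S$ gives $q\lambda/2\le2\lambda h/q$, that is, $4h\ge q^2$. This is a contradiction.
\end{proof}

Next we study how a pencil constrains the forms of higher degree.
For a pencil $f\colon X\to B$, the sheaves $R^if_*\omega_{X/B}$ are torsion free \cite{kollar-images} and weakly positive \cite[Theorem~1.2]{mourougane-takayama}.
As $B$ is a curve, they are vector bundles of non-negative degree.

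\begin{lemma}\label{lemma:forms}
Let $f\colon X\to B$ be a pencil of genus $g\ge1$ with smooth fibre $F$, and let $2\le p\le n$.
\begin{enumerate}
\item[(a)] We have $h^{2,0}(X)\ge g(q-g)$.
\item[(b)] If $h^{p-1,0}(F)=0$, then $h^{p+1,0}(X)\ge g\cdot h^{p,0}(X)$.
\item[(c)] If $h^{p-1,0}(F)\ne0$, then $h^{p,0}(X)\ge g-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge1$, the kernel of the restriction map $H^0(X,\Omega_X^k)\to H^0(F,\Omega_F^k)$ is the same for all smooth fibres, because it can be computed in singular cohomology.
Let $\sigma_1,\ldots,\sigma_r$ be a basis of a complement of this kernel.
Suppose that $\sum_jf^*\eta_j\wedge\sigma_j=0$ for holomorphic $1$-forms $\eta_j$ on $B$, and write locally $\eta_j=e_j(t)\,dt$.
Then $\sum_je_j(t)\sigma_j$ restricts to zero on the fibre over a general point $t$, so all $\eta_j$ vanish.
This shows $h^{k+1,0}(X)\ge gr$.

For $k=1$, the kernel is $f^*H^0(B,\Omega_B^1)$. So $r=q-g$, which proves (a).
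For $k=p$, consider the exact sequence
\[ 0\to\Omega_F^{p-1}\to\Omega_X^p|_F\to\Omega_F^p\to0\;. \]
If $h^{p-1,0}(F)=0$, it shows that a form in the kernel vanishes at all points of all smooth fibres. So $r=h^{p,0}(X)$, which proves (b).

The vector bundle $\mathcal E=R^{n-p}f_*\omega_{X/B}$ has rank $h^{n-p}(F,\omega_F)=h^{p-1,0}(F)$.
Since $B$ is a curve, the Leray spectral sequence gives a surjection $H^{n-p}(X,\omega_X)\to H^0(B,\omega_B\otimes\mathcal E)$.
By Serre duality, Hodge symmetry and the Riemann--Roch theorem,
\[ h^{p,0}(X)=h^{n-p}(X,\omega_X)\ge\deg\mathcal E+(g-1)\operatorname{rk}\mathcal E\;. \]
As $\deg\mathcal E\ge0$, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:converse}]
The assumption implies $q\ge3$. Suppose that the first inequality fails. Then
\[ h^{2,0}(X)<(a+1)(q-a-1)\le q^2/4\;, \]
so $X$ has a pencil of genus $g\ge q/2$ by Lemma~\ref{lemma:pencil}.
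Lemma~\ref{lemma:forms}(a) gives $g(q-g)<(a+1)(q-a-1)$, which means $q-g<a+1<g$.
Since $a<g-1$, part (c) of the same lemma shows $h^{p-1,0}(F)=0$. Now part (b) gives $h^{p+1,0}(X)\ge ga\ge(q-a)a$.
\end{proof}

For $3\le p\le n-1$, the first inequality in Theorem~\ref{theorem:converse} is sharp.
Indeed, take an $(n-1)$-dimensional variety from Proposition~\ref{proposition:outer} whose only non-zero outer Hodge numbers are $h^{1,0}=a+1$ and $h^{p,0}=a$.
Its product with a curve of genus $q-a-1$ has $h^{p,0}=a$, $h^{2,0}=(a+1)(q-a-1)$ and $h^{p+1,0}=a(q-a-1)$.

\begin{proof}[Proof of Corollary~\ref{corollary:density}]
By Proposition~\ref{proposition:outer}, all vectors with $h^{p,0}\ge h^{1,0}$ for $2\le p\le n$ occur. Their number is
\[ \sum_{q=0}^N(N-q+1)^{n-1}=\frac{N^n}n+O(N^{n-1})\;. \]
Any other vector which occurs has an entry $a=h^{p,0}$ with $0\le a\le q-1$, where $q=h^{1,0}$.
Theorem~\ref{theorem:converse} gives $a(q-1-a)\le N$; this is trivial for $a\in\{0,q-1\}$.
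For $q\ge2$ it implies $\min(a,q-1-a)\le2N/(q-1)$.
Summing over $q\le N$, we find $O(N\log N)$ possible pairs $(q,a)$. Each of them accounts for $O(N^{n-2})$ vectors.
\end{proof}

Finally, we show that linear lower bounds are needed in condition (iii) of Theorem~\ref{theorem:main} for all $n\ge2$, and in condition (ii) for all $n\ge3$.
Note that the outer Hodge numbers $(q,q-1,0,\ldots,0)$ satisfy (i).

\begin{proposition}\label{proposition:linear}
Suppose that $q\ge4$, $h^{2,0}(X)=q-1$ and $h^{3,0}(X)=0$. Then $l^{1,1}(X)\ge2q-7$. If $n\ge3$, then also $l^{2,1}(X)\ge q-4$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lemma:pencil} and~\ref{lemma:forms}(a), there is a pencil $f\colon X\to B$ of genus $g\ge q/2$ with $g(q-g)\le q-1$. Hence $g\ge q-1$.
By Lemma~\ref{lemma:forms}(b), a smooth fibre $F$ carries a non-zero holomorphic $1$-form $\alpha$, so $b_1(F)\ge2$.
If $n\ge3$, then also $b_2(F)\ge2$, because the class of $i\alpha\wedge\bar\alpha$ is non-zero and has square zero, so it is not proportional to an ample class.

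Let $j\colon B^0\to B$ be the inclusion of the set of regular values of $f$, and let $L_k=j_*j^*R^kf_*\QQ$.
By the decomposition theorem \cite{bbd}, $H^1(B,L_k)$ is a direct summand of $H^{k+1}(X,\QQ)$.
The Euler characteristic of $L_k$ is at most $(2-2g)\,b_k(F)$, so $b_{k+1}(X)\ge(2q-4)\,b_k(F)$.
It follows that $2(q-1)+h^{1,1}(X)\ge4q-8$ and, for $n\ge3$, that $2h^{2,1}(X)\ge4q-8$. These are the claimed inequalities.
\end{proof}

\begin{thebibliography}{vDdBP20}

\bibitem[BBD82]{bbd}
A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982), 5--171.

\bibitem[Cat91]{catanese}
F.~Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. \textbf{104} (1991), 263--289.

\bibitem[CH07]{cynk-hulek}
S.~Cynk and K.~Hulek, \emph{Higher-dimensional modular Calabi--Yau manifolds}, Canad. Math. Bull. \textbf{50} (2007), 486--503.

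\bibitem[vDdBP20]{dobben-paulsen}
R.~van Dobben de Bruyn and M.~Paulsen, \emph{The construction problem for Hodge numbers modulo an integer in positive characteristic}, Forum Math. Sigma \textbf{8} (2020), e45.

\bibitem[Fre71]{freitag}
E.~Freitag, \emph{\"Uber die Struktur der Funktionenk\"orper zu hyperabelschen Gruppen I}, J. Reine Angew. Math. \textbf{247} (1971), 97--117.

\bibitem[GA12]{gonzalez}
V.~Gonz\'alez-Alonso, \emph{A generalization of the Castelnuovo--de Franchis inequality}, arXiv:1211.2486.

\bibitem[Gow05]{goward}
R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4805--4812.

\bibitem[KN79]{kempf-ness}
G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Algebraic Geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, pp.~233--243.

\bibitem[Kol86]{kollar-images}
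J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem[Kol07]{kollar-resolution}
J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Annals of Mathematics Studies 166, Princeton University Press, 2007.

\bibitem[LP10]{lazarsfeld-popa}
R.~Lazarsfeld and M.~Popa, \emph{Derivative complex, BGG correspondence, and numerical inequalities for compact K\"ahler manifolds}, Invent. Math. \textbf{182} (2010), 605--633.

\bibitem[MT09]{mourougane-takayama}
C.~Mourougane and S.~Takayama, \emph{Extension of twisted Hodge metrics for K\"ahler morphisms}, J. Differential Geom. \textbf{83} (2009), 131--161.

\bibitem[PS19]{paulsen-schreieder}
M.~Paulsen and S.~Schreieder, \emph{The construction problem for Hodge numbers modulo an integer}, Algebra Number Theory \textbf{13} (2019), 2427--2434.

\bibitem[Sch15]{schreieder}
S.~Schreieder, \emph{On the construction problem for Hodge numbers}, Geom. Topol. \textbf{19} (2015), 295--342.

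\bibitem[Sim04]{simpson}
C.~Simpson, \emph{The construction problem in K\"ahler geometry}, Different Faces of Geometry, International Mathematical Series 3, Springer, 2004, pp.~365--402.

\bibitem[Voi03]{voisin}
C.~Voisin, \emph{Hodge theory and complex algebraic geometry I}, Cambridge Studies in Advanced Mathematics 76, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
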